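\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\z}{\mathbf z}
\newcommand{\x}{\mathbf x}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\Sreg}{\mathcal S_{\rm reg}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Stability of all multi-solitons of DNLS]{Stability of all multi-solitons
for the derivative Schr\"odinger equation}
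\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every multi-soliton of the derivative nonlinear Schr\"odinger
equation is orbitally stable in $H^s(\R)$ for each $s\ge0$, uniformly over its
isospectral family. The number of solitons, their speeds and their frequencies are
arbitrary; multiple eigenvalues and algebraic solitons are allowed. Consequently,
a sum of well separated traveling waves is stable in the energy space as soon as
the speeds are increasing. The stability estimate is linear for exponentially
decaying waves. For the algebraic traveling wave, the optimal modulus of stability
is $\delta^{1/4}$.
\end{abstract}
\maketitle

\section{Introduction}

We study the derivative nonlinear Schr\"odinger equation (DNLS)
\begin{equation}\label{DNLS}
i\partial_tu+\partial_x^2u+i\partial_x(|u|^2u)=0,\qquad u(0)=u_0\in H^s(\R).
\end{equation}
It models Alfv\'en waves in a plasma and is completely integrable \cite{KN}. The
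$L^2$ norm, written $\|\cdot\|$, is conserved and is invariant under the scaling
$\lambda^{1/2}u(\lambda^2t,\lambda x)$. The global theory is now complete.

\begin{theorem}[\cite{BP,HKNV,HKV,BLP}]\label{thm:gwp}
For each $s\ge0$, \eqref{DNLS} is globally well-posed in $H^s$. Schwartz data give
Schwartz solutions, and an $H^s$-bounded set of such data gives solutions which are
bounded in $H^s$ uniformly in $t\in\R$.
\end{theorem}

The traveling waves are $e^{i\omega t}Q_{\omega,c}(x-ct)$, where
$Q_{\omega,c}=\phi\exp\big(\frac{ic}2x-\frac{3i}4\int_{-\infty}^x\phi^2\big)$ and
\[
\phi^2=\frac{4\omega-c^2}{\sqrt\omega\cosh(\sqrt{4\omega-c^2}\,x)-c/2}
\ \ (c^2<4\omega),\qquad
\phi^2=\frac{4c}{1+c^2x^2}\ \ (c=2\sqrt\omega>0).
\]
They are called \emph{bright} and \emph{algebraic}, respectively. Such a wave is
labeled by its eigenvalue
\begin{equation}\label{eig}
\zeta=\tfrac14\big(-c+i\sqrt{4\omega-c^2}\big)\in
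\Lambda=\{re^{i\theta}:r>0,\ 0<\theta\le\pi\}.
\end{equation}

A single bright wave is orbitally stable in $H^1$ by Guo--Wu \cite{GW} and
Colin--Ohta \cite{CO}, and in $L^2$ by Yang--Fan--Liu \cite{YFL}. For the algebraic
wave, Kwon--Wu \cite{KW} obtained a conditional result modulo scaling, and
Shen--Wu--Yang \cite{SWY} recently proved orbital stability in $H^1$.

For several waves, Miao--Tang--Xu \cite{MTX} proved the $H^1$ stability of the sum
of two distant bright waves under the assumptions
\begin{equation}\label{old}
0<c_1<c_2,\qquad c_1<2\,\frac{\omega_2-\omega_1}{c_2-c_1}<c_2 .
\end{equation}
Le Coz--Wu \cite{LW} treated $N$ bright waves under restrictions of the same kind.
Jenkins--Liu--Perry--Sulem \cite{JLPS} proved the asymptotic stability of bright
$N$-solitons with simple eigenvalues, for perturbations in the weighted space
$H^{2,2}$.

To state our results we first describe the multi-solitons. A \emph{spectrum} is an
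unordered tuple $\z=(\zeta_1,\dots,\zeta_N)$ of points of $\Lambda$, with
repetitions allowed. It is \emph{bright} if it lies in $\C_+=\{\Im\zeta>0\}$, and
\emph{simple} if its points are distinct. Write $A^*(\zeta)=\overline{A(\bar\zeta)}$
and
\[
P_\z(\zeta)=\prod_j(1-\zeta/\zeta_j),\qquad \Theta(\z)=\sum_j\arg\zeta_j .
\]
Let $\mathcal X_N$ be the set of pairs $p=(A,B)$ of complex polynomials in $\zeta$
with $A(0)=1$ and $\deg A=N>\deg B$. Denoting coefficients by subscripts, put
\[
F(p)=AA^*+\zeta BB^*,\quad q(p)=2i\,\overline{B_{N-1}}/\overline{A_N},\quad
X_\z=\{p\in\mathcal X_N:F(p)=P_\z P_\z^*\}.
\]
A \emph{free solution} is a curve $p:\R\to X_\z$ such that
\begin{equation}\label{free}
A_x=-\zeta QB,\qquad B_x=2i\zeta B+\bar QA,\qquad Q=q(p).
\end{equation}
The set $\M_\z$ of \emph{multi-solitons with spectrum $\z$} consists of the functions
$Q$ given by free solutions with $A,B$ coprime. These are the $N$-fold Darboux
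transforms of zero. For $N=1$ we get the orbit of $Q_{\omega,c}$ under translations
and phase rotations, and for simple bright $\z$ the classical $N$-solitons. In
general $\M_\z$ also covers breathers, multiple-pole solutions and multi-solitons
with algebraic components. Our main result holds for all of them.

\begin{theorem}\label{thm:main}
Let $s\ge0$ and let $\z$ be any spectrum. For every $\epsilon>0$ there is
$\delta>0$ such that
\[
\dist_{H^s}(u_0,\M_\z)<\delta\quad\Longrightarrow\quad
\sup_{t\in\R}\dist_{H^s}(u(t),\M_\z)<\epsilon .
\]
\end{theorem}

For bright spectra the estimate is linear.

\begin{theorem}\label{thm:lip}
Let $s\ge0$ and let $\z$ be bright. There are $C,\delta_0>0$ such that, if
$\delta=\dist_{H^s}(u_0,\M_\z)<\delta_0$, then
\[
\sup_{t\in\R}\dist_{H^s}(u(t),\M_{\z'})\le C\delta
\]
for some bright $\z'$ with $|P_{\z'}-P_\z|\le C\delta$. If $\z$ is simple, one can
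take $\z'=\z$.
\end{theorem}

Next, we remove the restrictions in \cite{MTX,LW}.

\begin{theorem}\label{thm:sum}
Let $Q_k=Q_{\omega_k,c_k}$, $1\le k\le N$, be bright or algebraic, with
$c_1<\dots<c_N$. For every $\epsilon>0$ there are $\delta_0,L_0>0$ such that, if
\[
\Big\|u_0-\sum_ke^{i\gamma_k^0}Q_k(\cdot-x_k^0)\Big\|_{H^1}\le\delta<\delta_0,
\qquad x^0_{k+1}-x^0_k\ge L>L_0,
\]
then there are $C^1$ functions $x_k(t),\gamma_k(t)$ with $|x_k(0)-x_k^0|\le1$,
$|\dot x_k-c_k|\le\epsilon$ and
\begin{equation}\label{sumest}
\sup_{t\ge0}\Big\|u(t)-\sum_ke^{i\gamma_k(t)}Q_k(\cdot-x_k(t))\Big\|_{H^1}\le\epsilon .
\end{equation}
If all $Q_k$ are bright, the left side is at most $C(\delta+e^{-\sigma L})$, where
$C,\sigma>0$ depend only on the $(\omega_k,c_k)$.
\end{theorem}

Finally, the linear estimate is false at the endpoint, and we find the correct one.

\begin{theorem}\label{thm:alg}
Let $s\ge0$ and let $\M$ be the orbit of an algebraic wave. There is $C>0$ such that
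for all small $\delta>0$,
\[
C^{-1}\delta^{1/4}\le
\sup\big\{\dist_{H^s}(u(t),\M):t\in\R,\ \dist_{H^s}(u_0,\M)\le\delta\big\}
\le C\delta^{1/4}.
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item In Theorem \ref{thm:main}, $\delta$ does not depend on the positions and phases
of the solitons, and collisions are allowed. The range $s\ge0$ is the whole
well-posedness range.
\item The paper \cite{MTX} uses the unknown
$u\exp(\frac{3i}4\int_{-\infty}^x|u|^2)$. This gauge map is bi-Lipschitz on bounded
sets of $H^1$. It sends a separated sum of bright waves to a sum of gauged waves with
shifted phases, up to $O(e^{-\sigma L})$. So Theorem \ref{thm:sum} gives the main
theorem of \cite{MTX} with \eqref{old} replaced by $c_1<c_2$.
\item We do not obtain a rate when $N\ge2$ and some wave is algebraic.
\item Proving stability by removing solitons with a B\"acklund transformation and
adding them back is a known strategy; see \cite{MP,KT} for the cubic NLS and
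\cite{YFL,SWY} for one DNLS wave. The loss of mass under this transformation and the
winding formula \eqref{wind} come from \cite{BP,HKV}, and \cite{SWY} used the latter
to find the eigenvalue near one algebraic wave. Decomposing into distant
multi-solitons and reassembling them follows the plan of Killip--Vi\c{s}an \cite{KV}
for KdV. The bifurcation of embedded eigenvalues was studied in \cite{KPR}. The main
new tools here are an ODE on the compact sets $X_\z$, which stays regular when
eigenvalues merge or reach the real axis, and a degree argument which glues
multi-solitons with exactly the prescribed spectrum.
\end{enumerate}
\end{remark}

Section \ref{s:darboux} develops the Darboux matrices, and Section \ref{s:decomp}
contains the compactness results. Theorems \ref{thm:main} and \ref{thm:lip} are
proved in Section \ref{s:multi}, Theorem \ref{thm:sum} in Section \ref{s:sum}, and
Theorem \ref{thm:alg} in Section \ref{s:alg}. Appendix \ref{a:comp} passes from $L^2$
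to $H^s$, and Appendix \ref{a:glue} gives the degree argument.

\section{Properties of the Darboux matrices}\label{s:darboux}

\subsection{The spectral problem}
We write the Kaup--Newell problem as
\begin{equation}\label{lax}
\psi_x=\LL_u\psi,\qquad
\LL_u=\begin{pmatrix}-i\zeta&-\zeta u\\ \bar u&i\zeta\end{pmatrix};
\end{equation}
the usual form is obtained for $(\psi_1,-\lambda\psi_2)$ with $\lambda^2=\zeta$. For
$u\in L^2$ and $\zeta\in\C_+$, the left Jost solution is $e^{-i\zeta x}\mu^u$, where
\begin{equation}\label{volt}
\mu_1(x)=1-\zeta\int_{-\infty}^xu\mu_2,\qquad
\mu_2(x)=\int_{-\infty}^xe^{2i\zeta(x-y)}\bar u\mu_1\,dy .
\end{equation}
By Young's inequality, the $n$-th term of the Volterra series for $\mu_1$ is at most
$(|\zeta|\|u\|^2/2\Im\zeta)^n/n!$. So \eqref{volt} has a unique bounded solution,
holomorphic in $\zeta$. Moreover $\mu_1\in L^\infty$ and $a_u(\zeta)=\mu_1(+\infty)$
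are smooth functions of $u\in L^2$, with derivatives bounded in terms of $\|u\|$ and
$|\zeta|/\Im\zeta$. The right Jost solution $e^{i\zeta x}\nu^u$, with
$\nu(+\infty)=(0,1)$, is constructed in the same way, and $a_u=\det(\mu,\nu)$.

We use the following facts from \cite{KN,BP,HKV}. The function $a_u$ is conserved
along Schwartz solutions. The set $\Sreg$ of Schwartz functions for which $a_u$ has
no real zeros and only simple zeros in $\C_+$ is dense in the Schwartz space. If $u$
is Schwartz and $a_u$ has no zero on the ray $\arg\zeta=\vartheta\in(0,\pi)$, then
\begin{equation}\label{wind}
\|u\|^2=4\pi\,\#\{\text{zeros of $a_u$ with }\arg\zeta>\vartheta\}
-2\Delta_\vartheta\arg a_u ,
\end{equation}
where $\Delta_\vartheta$ is the variation along the ray from $0$ to $\infty$.

Also, if $v$ is a Schwartz solution with $\|v\|\le1$, we may rescale it so that
$\|v(0)\|_{\dot H^s}=1$ (when $s>0$, $v\neq0$). Theorem \ref{thm:gwp} then gives
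\begin{equation}\label{apriori}
\sup_t\|v(t)\|_{H^s}\lesssim_s\|v(0)\|_{H^s}.
\end{equation}

\subsection{Darboux matrices}
For $p\in\mathcal X_N$ put
\[
T=T(p)=\begin{pmatrix}A&-\zeta B^*\\B&A^*\end{pmatrix},\qquad
g(p)=A_N/\overline{A_N}.
\]
Then $\det T=F(p)$ and $\adj T=T(A^*,-B)$. Products of such matrices have the same
form, and the degrees add. On $X_\z$ we have $|A|^2+\zeta|B|^2=|P_\z|^2$ for real
$\zeta$, and $|A_N|=\prod|\zeta_j|^{-1}$. Hence the union of the $X_\z$ over a compact
set of spectra is compact in $\mathcal X_N$.

The relation $T_x=\LL_uT-T\LL_v$ is equivalent to
\begin{equation}\label{D}
A_x=\zeta(\bar vB^*-uB),\quad B_x=2i\zeta B+\bar uA-\bar vA^*,\quad u=g(p)v+q(p).
\end{equation}
The last equation is the coefficient of $\zeta^N$ in the second. If either $u$ or $v$
is prescribed in $L^2$, then \eqref{D} is an ODE for $p$, affine in the prescribed
function. It preserves $F$, so its solutions in $X_\z$ are global. The case $v=0$ is
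\eqref{free}. The top coefficient of the first equation gives
\begin{equation}\label{AN}
\partial_xA_N=\tfrac1{2i}(|u|^2-|v|^2)A_N .
\end{equation}
Suppose that the zeros $\alpha_j(x)$ of $A$ avoid $(-\infty,0]$, as is automatic for
bright $\z$. Then $\beta=\sum\arg\alpha_j$, with $|\arg\alpha_j|<\pi$, satisfies
\begin{equation}\label{beta}
2\beta_x=|u|^2-|v|^2 .
\end{equation}
For $N=1$ and $\zeta_1=re^{i\theta}$, the condition $p\in X_\z$ reads
\begin{equation}\label{one}
A=1-\zeta/(re^{i\beta}),\qquad |q|^2=8r(\cos\beta-\cos\theta),\qquad|\beta|\le\theta .
\end{equation}

\begin{lemma}\label{l:param}
Let $\z$ be simple and bright. For $w\in(\PP)^N$ there is a unique
$p=\TT_\z(w)\in X_\z$ with $\ker T(\zeta_j)=\C(1,w_j)$ for all $j$, where
$\C(1,\infty)$ means $\C(0,1)$. The map $\TT_\z$ is a homeomorphism onto $X_\z$ and is
smooth in $(\z,w)$.
\end{lemma}

\begin{proof}
For $N=1$ and $\psi\in\C^2\setminus0$, let
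$D=(|\psi_1|^2+\bar\zeta_1|\psi_2|^2)/\Im\zeta_1\ne0$ and
\begin{equation}\label{explicit}
A=1-\frac{\zeta\bar D}{\zeta_1D},\qquad
B=\frac{2i\bar\psi_1\psi_2}{\bar\zeta_1\bar D},\qquad\text{so that}\quad
q=-4\,\frac{\bar\zeta_1}{\zeta_1}\frac{\bar D}{D^2}\,\psi_1\bar\psi_2 .
\end{equation}
One checks that $T(\zeta_1)\psi=0$, and hence $p\in X_\z$. In general take a product
$T_N\cdots T_1$ of such matrices, where $T_j(\zeta_j)$ annihilates
$(T_{j-1}\cdots T_1)(\zeta_j)(1,w_j)$.

Since $\det T$ has simple zeros, $T(\zeta_j)$ has rank one for every $p\in X_\z$. If
$\tilde T$ has the same kernels, then $\tilde T\adj T=T(\hat A,\hat B)$ vanishes on
$\z$. So $F$ divides $\hat A$ and $\hat B$, which forces $\hat A=F$, $\hat B=0$ and
$\tilde T=T$.
\end{proof}

Note that $w_j=0$ exactly when $\zeta_j$ is a common zero of $A$ and $B$, and
$w_j=\infty$ exactly when $\bar\zeta_j$ is one. If $p=Gp'$ with a polynomial $G$, then
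\begin{equation}\label{factor}
q(p)=q(p'),\qquad w_j(p)=w_j(p')\,G(\zeta_j)/G^*(\zeta_j)
\end{equation}
for $\zeta_j$ in the spectrum of $p'$. Along a solution of \eqref{D}, the kernel of
$T(\zeta_j)$ is transported by $\LL_v$ and its range by $\LL_u$. In particular the
free solutions are given by $w_j=b_je^{2i\zeta_jx}$, and they are coprime exactly when
$b\in(\C^*)^N$.

\subsection{Removal of eigenvalues}
We call $(u,v,p)$ a \emph{dressing} with spectrum $\z$ if $u,v\in L^2$, the curve
$p:\R\to X_\z$ solves \eqref{D}, the zeros of $A$ avoid $(-\infty,0]$, and
\begin{equation}\label{mass}
p(-\infty)=(P_\z^*,0),\qquad p(+\infty)=(P_\z,0),\qquad\|u\|^2=\|v\|^2+4\Theta(\z).
\end{equation}
By uniqueness for \eqref{volt}, any dressing satisfies
\begin{equation}\label{jost}
T\mu^v=P_\z^*\mu^u,\qquad a_u=a_vP_\z/P_\z^*\qquad\text{on }\C_+ .
\end{equation}

\begin{lemma}\label{l:remove}
Let $u\in L^2$ and let $a_u$ vanish on a bright spectrum $\z$, with multiplicity. Then
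there is a dressing $(u,v,p)$ with spectrum $\z$. In particular
$\|u\|^2\ge4\Theta(\z)$.
\end{lemma}

\begin{proof}
Let $N=1$. The two Jost solutions at $\zeta_1$ are multiples of one solution $\psi$.
Solve \eqref{D} with $u$ prescribed and with $T(0,\zeta_1)$ of range $\C\psi(0)$. The
range at $x$ is then $\C\psi(x)$, so $(A^*,-B)$ is given by \eqref{explicit} with
$\psi(x)$. Since $\psi_2/\psi_1$ tends to $0$ at $-\infty$ and to $\infty$ at
$+\infty$, we obtain the limits in \eqref{mass}. Integrating \eqref{beta} shows that
$v\in L^2$ and gives the mass identity. For general $N$, iterate using \eqref{jost}
and multiply the matrices.
\end{proof}

Each step $u\mapsto v$ is the classical B\"acklund transformation. We use its known
covariance: if $u(t)$ is a Schwartz solution of \eqref{DNLS}, then so is $v(t)$; see
\cite{PSS} and \cite[Section 2]{SWY}.

\subsection{The multi-solitons}
\begin{lemma}\label{l:multi}
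\begin{enumerate}
\item Every free solution in $X_\z$ is $Gp'$, where $G$ is a fixed polynomial with
$G(0)=1$ and $p'$ is a free solution, coprime for all $x$, with spectrum contained in
$\z$.
\item If $p$ is a coprime free solution in $X_\z$, then $(Q,0,p)$ is a dressing. In
particular $\|Q\|^2=4\Theta(\z)$ and $a_Q=P_\z/P_\z^*$. The zeros of $A$ lie in
$\C_-$ for $x\ll0$ and in $\C_+$ for $x\gg0$.
\item The function $Q\in\M_\z$ determines $\z$.
\item If $N=1$, then $\M_\z$ is the orbit of the wave with eigenvalue \eqref{eig}.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $p'$ is free, so is $Gp'$. Factor $p$ at any one point and use uniqueness for
\eqref{free}.

(2) If $A(\zeta)=0$ with $\zeta<0$, then $\zeta|B|^2=|P_\z|^2$, so $B(\zeta)=0$, which
is impossible. Thus $\beta$ is defined and bounded, and $Q\in L^2$ by \eqref{beta}.
Any limit of translates $p(\cdot+x_n)$, $|x_n|\to\infty$, therefore satisfies
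$B_x=2i\zeta B$, which forces $B=0$. The set
\[
\mathcal E=\{p\in X_\z:B=0\}
\]
is finite, so $p(-\infty)=(A_-,0)$ exists. By \eqref{volt}, $(A,B)=A_-\mu^Q$ on
$\C_+$. By coprimality $A_-$ has no zero in $\C_+$, so $A_-=P_\z^*$.

A zero $\alpha\in\C_+$ of $A(x,\cdot)$ is now a zero of $a_f$ for
$f=Q1_{(-\infty,x)}$. Lemma \ref{l:remove} gives $4\arg\alpha\le\int_{-\infty}^x|Q|^2$.
As the zeros tend to $\bar\z$, they lie in $\C_-$ for $x\ll0$, and
$\beta(-\infty)=-\Theta(\z)$. The symmetry $p(x)\mapsto(A^*,B^*)(-x)$ of \eqref{free}
gives the statements at $+\infty$, and \eqref{beta} gives the mass.

(3) The quotient $B/A=\mu_2^Q/\mu_1^Q$ determines $p$, and hence $F(p)$.

(4) By \eqref{free}, \eqref{beta} and \eqref{one}, $\rho=|Q|^2>0$ satisfies
$\rho_x^2=\rho^2(4\omega-c^2+c\rho-\rho^2/4)$ and $(\arg Q)_x=c/2-3\rho/4$. These are
the equations of $Q_{\omega,c}$.
\end{proof}

The next lemma reduces all estimates to $L^2$. Its proof is in Appendix \ref{a:comp}.

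\begin{lemma}\label{l:comp}
Let $s\ge0$, and let spectra range over a compact subset of $\Lambda^N$. Then
multi-solitons, and their polynomials $B$, are uniformly bounded in $H^s$. Let
$(u,v,p)$ be a dressing with spectrum $\z'$ such that $u$ or $v$ lies in a fixed ball
of $H^s$. For $Q\in\M_\z$ put $d=\|u-Q\|+\|v\|+|P_{\z'}-P_\z|$. Then
\[
\|u-Q\|_{H^s}\lesssim\|v\|_{H^s}+d,\qquad \|v\|_{H^s}\lesssim\|u-Q\|_{H^s}+d .
\]
\end{lemma}

\section{Decomposition of the functions close to the multi-solitons}\label{s:decomp}

\begin{proposition}\label{p:decomp}
Let $(u_n,v_n,p_n)$ be dressings with spectra $\z_n\to\z$ and $\|v_n\|\to0$. Along a
subsequence there are a partition of $\z$ into nonempty $\z^1,\dots,\z^m$, functions
$Q^k\in\M_{\z^k}$, and points with $x_n^{k+1}-x_n^k\to\infty$, such that
\begin{equation}\label{decomp}
\Big\|u_n-\sum_kQ^k(\cdot-x_n^k)\Big\|\to0 .
\end{equation}
\end{proposition}

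\begin{proof}
\step{Step 1: Profiles.}
For any points $y_n$, a subsequence of $p_n(\cdot+y_n)$ converges locally uniformly to
a free solution $p$ in $X_\z$, and $u_n(\cdot+y_n)\to q(p)$ in $L^2_{\rm loc}$. If
$p(0)\notin\mathcal E$, then by Lemma \ref{l:multi} $q(p)$ is a multi-soliton whose
spectrum is a nonempty part of $\z$. Its mass is at least $4\min\arg\zeta_j$. So we can
extract a finite maximal family of mutually diverging sequences $x_n^k$ with such
limits $p^k$. Put $Q^k=q(p^k)\in\M_{\z^k}$.

Let $\eta>0$ be small. By maximality, for large $R$ and then large $n$, the curve $p_n$
stays within $\eta$ of a single point of $\mathcal E$ on each component $I$ of
$\R\setminus\bigcup_k(x_n^k-R,x_n^k+R)$. By \eqref{AN},
$\int_I|u_n|^2\le\|v_n\|^2+C\eta$. This proves \eqref{decomp}, and comparing masses
gives $\sum_k\Theta(\z^k)=\Theta(\z)$.

\step{Step 2: The spectra form a partition.}
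Let $\zeta_*$ have multiplicity $n_*$ in $\z$ and $n_*^k$ in $\z^k$. By Step 1 it
suffices to show that $\sum_kn_*^k\le n_*$. Take a small disc $\mathbb D$ about
$\zeta_*$, and let $\ell_n(x)$ count the zeros of $A_n(x,\cdot)$ in
$\mathbb D\cap\C_+$. These zeros never meet $(-\infty,0]$. So on each $I$ the count
$\ell_n$ is constant and lies in $[0,n_*]$. We claim that for large $R$ and $n$,
\[
\ell_n(x_n^k+R)-\ell_n(x_n^k-R)=n_*^k .
\]

Write $p^k=G(A',B')$ as in Lemma \ref{l:multi}(1). By Lemma \ref{l:multi}(2), the zeros
of $A'(-R,\cdot)$ lie in $\C_-$, while exactly $n_*^k$ zeros of $A'(R,\cdot)$ lie in
$\mathbb D\cap\C_+$ and none on its boundary. If $\zeta_*\in\C_+$, the claim follows
from Hurwitz's theorem. If $\zeta_*<0$, choose a smaller closed disc $\mathbb D'$ about
$\zeta_*$ containing no zero of $A'(y,\cdot)$ for $|y|\le R$. For large $n$, no zero of
$A_n$ crosses $\partial(\mathbb D'\cap\C_+)$ while $|x-x_n^k|\le R$. So only the zeros
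outside $\mathbb D'$ contribute to the change of $\ell_n$, and Hurwitz's theorem again
gives the claim. Summing over $k$ ends the proof.
\end{proof}

Conversely, distant multi-solitons can be glued without changing the spectrum. This is
proved in Appendix \ref{a:glue}.

\begin{proposition}\label{p:glue}
Let $Q^k\in\M_{\z^k}$, $1\le k\le m$, and let $\z$ be the union of the $\z^k$, with
multiplicity. Then, as $\min_k(x_{k+1}-x_k)\to\infty$,
\[
\dist_{L^2}\Big(\sum_kQ^k(\cdot-x_k),\M_\z\Big)\to0 .
\]
In particular every $\M_\z$ is nonempty.
\end{proposition}

Together with Lemma \ref{l:comp}, the two propositions give the following.

\begin{corollary}\label{c:static}
If $(u_n,v_n,p_n)$ are dressings with spectra $\z_n\to\z$ and $\|v_n\|_{H^s}\to0$, then
$\dist_{H^s}(u_n,\M_\z)\to0$.
\end{corollary}

The function $a_Q$ does not see the real points of $\z$. Nevertheless they persist under
perturbation.

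\begin{lemma}\label{l:persist}
If $u_n\in\Sreg$ and $\dist_{L^2}(u_n,\M_\z)\to0$, then for large $n$ the function
$a_{u_n}$ vanishes on a simple bright spectrum $\z_n$, with $\z_n\to\z$.
\end{lemma}

\begin{proof}
Choose $Q_n\in\M_\z$ with $\|u_n-Q_n\|\to0$. We may pass to subsequences.

\step{Step 1: The arguments.}
On a ray $\arg\zeta=\vartheta$ which avoids $\z$, we have $a_{u_n}P_\z^*/P_\z\to1$
uniformly. Directly,
\[
\Delta_\vartheta\arg(P_\z/P_\z^*)=2\pi\,\#\{j:\arg\zeta_j>\vartheta\}-2\Theta(\z).
\]
Since $\|u_n\|^2\to4\Theta(\z)$, \eqref{wind} shows that for large $n$, $a_{u_n}$ has
exactly $\#\{j:\arg\zeta_j>\vartheta\}$ zeros with argument above $\vartheta$. Let $\z_n$
consist of the $N$ zeros with argument above $\vartheta_0=\frac12\min\arg\zeta_j$. Varying
$\vartheta$, we see that their arguments converge to those of $\z$.

\step{Step 2: The moduli.}
By Proposition \ref{p:decomp} for $Q_n$, we can write $u_n=f_n+h_n$ with
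$\|h_n\|^2\le\vartheta_0/2$ and $\|f_n\|_{L^1}+\|f_n\|_{L^\infty}\le K$. Remove only one
zero $re^{i\theta}\in\z_n$ by Lemma \ref{l:remove}. Since $|v|=|u_n-q|$,
\[
\beta_x=\Re(u_n\bar q)-\tfrac12|q|^2\le|h_n|^2+|f_n||q|-\tfrac14|q|^2 .
\]
There is an interval $I$ on which $\beta$ runs from $-\theta/2$ to $\theta/2$ with
$|\beta|\le\theta/2$. There $|q|\sim\sqrt r$ by \eqref{one}, and
\[
\int_I\big(|f_n||q|-\tfrac14|q|^2\big)\ge\vartheta_0/2 .
\]
Hence $\sqrt r\,K\gtrsim1$. Also $|q|<4K$ somewhere in $I$, so $\sqrt r\lesssim K$.

\step{Step 3: The limit.}
We may now assume that $\z_n$ converges to a spectrum $\z'$ with
$\Theta(\z')=\Theta(\z)$. Removing $\z_n$ gives dressings with $\|v_n\|\to0$ by
\eqref{mass}. So Proposition \ref{p:decomp} applies to both $u_n$ and $Q_n$. Up to
translation, the profiles are the nonzero weak limits of translates, so they are the same
for the two sequences. Lemma \ref{l:multi}(3) gives $\z'=\z$.
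\end{proof}

\section{Stability of the multi-solitons}\label{s:multi}

\subsection{Proof of Theorem \ref{thm:main}}
Otherwise there are solutions $u_n$ and times $t_n$ with
\[
\dist_{H^s}(u_n(0),\M_\z)\to0,\qquad\dist_{H^s}(u_n(t_n),\M_\z)\ge\epsilon/2 .
\]
By well-posedness we may take $u_n(0)\in\Sreg$. Lemma \ref{l:persist} provides zeros
$\z_n\to\z$ of the conserved function $a_{u_n}$. Removing them at each time, we obtain
Schwartz solutions $v_n(t)$ with
\[
\|v_n\|^2=\|u_n\|^2-4\Theta(\z_n)\to0 .
\]
Lemma \ref{l:comp} gives $\|v_n(0)\|_{H^s}\to0$, so $\|v_n(t_n)\|_{H^s}\to0$ by
\eqref{apriori}. Corollary \ref{c:static} at time $t_n$ yields a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:lip}}
We need a quantitative form of Corollary \ref{c:static}, uniform as eigenvalues merge.

\begin{proposition}\label{p:lip}
Fix $N$ and a closed disc $K\subset\C_+$. If $(u,v,p)$ is a dressing with simple spectrum
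$\z\subset K$ of size $N$ and $\|v\|$ is small, then
$\dist_{L^2}(u,\M_\z)\lesssim\|v\|$. The constants depend only on $K$ and $N$.
\end{proposition}

\begin{proof}
Let $K'\subset\C_+$ be a larger concentric disc and let $J=(\mu^v,\nu^v)$. By
\eqref{volt}, for $\zeta\in K'$ the diagonal entries of $J-I$ are $O(\|v\|^2)$. The other
entries are $O(\varrho(x))$, where $\varrho=e^{-\sigma|\cdot|}*|v|$ for some $\sigma>0$.
Note that $\|\varrho\|_{L^2\cap L^\infty}\lesssim\|v\|$.

The kernel of $T(x,\zeta_j)$ is spanned by $J(x,\zeta_j)(1,b_je^{2i\zeta_jx})$ for some
$b_j\in\PP$. The limits in \eqref{mass} exclude $b_j=0$ and $b_j=\infty$. For
$0\le\tau\le1$ put $J_\tau=I+\tau(J-I)$, and let $p_\tau(x)\in X_\z$ have the kernels
$\C J_\tau(x,\zeta_j)(1,b_je^{2i\zeta_jx})$. Then $p_1=p$ and $Q=q(p_0)\in\M_\z$.

Fix $x$, and write $T=T(p_\tau)$ and $h=(\partial_\tau J_\tau)J_\tau^{-1}$. The diagonal
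part $h_d$ of $h$ is $O(\|v\|^2)$ and the rest is $O(\varrho)$. Differentiating the kernel
condition shows that $\partial_\tau T+Th$ annihilates $\ker T(\zeta_j)$, which is the range
of $\adj T(\zeta_j)$. So $Y=\partial_\tau T\adj T$ agrees on $\z$ with the holomorphic
matrix
\[
Z=Fh_d-Th\adj T,\qquad\text{where}\quad|Z|\lesssim\varrho+\|v\|^2|B_\tau|\ \text{ on }K'.
\]
The bound holds because $Z=0$ if $B_\tau=0$ and $h$ is diagonal.

Now $Y=T(\hat A,\hat B)$, where $\hat A/\zeta$ and $\hat B$ are polynomials of degree less
than $2N$. The first column of $Z$ gives their values on $\z$, and the second gives their
values on $\bar\z$. Hermite's contour formula for the interpolating polynomial, on
$\partial K'\cup\partial\bar K'$, bounds their coefficients by $C\sup_{K'}|Z|$. Evaluating
$\partial_\tau T=YT/F$ at fixed positive values of $\zeta$, we get
$|\partial_\tau p_\tau|\lesssim\varrho+\|v\|^2|B_\tau|$. By Gronwall's inequality,
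\[
|p-p_0|\lesssim\varrho+\|v\|^2|B_0|.
\]
Since $\|B_0\|\lesssim1$ by Lemma \ref{l:comp}, we conclude that
$\|u-Q\|\le\|v\|+\|q(p)-q(p_0)\|\lesssim\|v\|$.
\end{proof}

\step{Step 1: The radiation is of size $\delta$.}
Let $K\subset\C_+$ be a closed disc with $\z$ in its interior. As $a_Q=P_\z/P_\z^*$ on
$\M_\z$, for $u$ in a uniform $L^2$-neighborhood of $\M_\z$ the function $a_u$ has exactly
$N$ zeros $\z(u)$ in $K$. By the residue theorem, $P_{\z(u)}$ and $\Theta(\z(u))$ are smooth
functions of $u$ with uniformly bounded derivatives. The function
$\|u\|^2-4\Theta(\z(u))$ is nonnegative by Lemma \ref{l:remove} and vanishes on $\M_\z$, so
its gradient vanishes there too. Hence $\z'=\z(u_0)$ satisfies
\[
|P_{\z'}-P_\z|\lesssim\delta,\qquad\|u_0\|^2-4\Theta(\z')\lesssim\delta^2 .
\]

\step{Step 2: Propagation.}
Suppose $u_0\in\Sreg$, and remove $\z'$. Then $\|v\|\lesssim\delta$. Lemma \ref{l:comp} and
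\eqref{apriori} give $\sup_t\|v(t)\|_{H^s}\lesssim\delta$. Proposition \ref{p:lip} and Lemma
\ref{l:comp} give $\dist_{H^s}(u(t),\M_{\z'})\lesssim\delta$.

For general $u_0$, approximate by $u_0^n\in\Sreg$ and fix $t$. We can pass to the limit
because $\z(u_0^n)\to\z'$, so that all of $\M_{\z(u_0^n)}$ is $o(1)$-close to $\M_{\z'}$ by
Corollary \ref{c:static}.

\step{Step 3: Simple spectra.}
If $\z$ is simple, the elements of $\M_\z$ are
\begin{equation}\label{Qy}
Q_{\z,y,\gamma}(x)=q\circ\TT_\z\big((e^{2i\zeta_j(x-y_j)+i\gamma_j})_j\big),
\qquad y,\gamma\in\R^N .
\end{equation}
The function $q\circ\TT_\z(w)$ is smooth and vanishes for $w\in\{0,\infty\}^N$. Thus
\begin{equation}\label{decay}
|Q_{\z,y,\gamma}(x)|+|\nabla_\z Q_{\z,y,\gamma}(x)|\lesssim\sum_je^{-\sigma|x-y_j|}.
\end{equation}
Since $|\z'-\z|\lesssim\delta$, this and Lemma \ref{l:comp} give
$\|Q_{\z',y,\gamma}-Q_{\z,y,\gamma}\|_{H^s}\lesssim\delta$. \qed

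\section{Stability of the sum of traveling waves}\label{s:sum}

We prove Theorem \ref{thm:sum}. Let $\z$ be the simple spectrum formed by the eigenvalues
of the $Q_k$. Put
\[
S(\x,\gamma)=\sum_ke^{i\gamma_k}Q_k(\cdot-x_k),\qquad
\Sigma_L=\{\x:x_{k+1}-x_k\ge L\text{ for all }k\}.
\]
Let $\mathcal U(\eta,L)$ be the open $\eta$-neighborhood in $H^1$ of the sums with
$\x\in\Sigma_L$. Below, $\eta_0$ is small and fixed and $L$ is large. The orbits of the
$Q_k$ are distinct, so two $3\eta_0$-close sums of these waves with distant centers have
their centers within $1/4$ of each other. We put $\tau(L)=e^{-\sigma L}$ if all waves are
bright, and $\tau(L)=1/L$ otherwise. The constant $\sigma>0$ may decrease from line to line.

\step{Step 1: Modulation.}
Let $\chi\in C_c^\infty$ be odd, nonzero, and nonnegative on $\R_+$. Since $|Q_k|$ is even
and strictly decreasing in $|x|$, the function $y\mapsto\int\chi(x-y)|Q_k|^2dx$ vanishes
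only at $y=0$, and this zero is simple. So for $f\in\mathcal U(\eta_0,L/2)$ there is a
unique $x_k(f)$ within $1$ of the $k$-th center with
\[
\int\chi(x-x_k(f))|f|^2\,dx=0 .
\]
Let $\gamma_k(f)$ be the argument of $\int\chi^2\,\overline{Q_k}\,f(\cdot+x_k(f))$. If such
an $f$ is $\eta$-close to a sum with distant centers, the implicit function theorem gives
\begin{equation}\label{mod}
\|f-S(\x(f),\gamma(f))\|_{H^1}\lesssim\eta+\tau(L).
\end{equation}
Along a solution these parameters are $C^1$ in $t$. We have
$\partial_t|u|^2+\partial_xj(u)=0$ with $j(u)=2\Im(\bar uu_x)+\frac32|u|^4$, and
$j(Q_k)=c_k|Q_k|^2$. Therefore
\begin{equation}\label{speed}
\dot x_k=\frac{\int\chi'(x-x_k)j(u)\,dx}{\int\chi'(x-x_k)|u|^2dx}=c_k+O(\eta+\tau(L)).
\end{equation}

\step{Step 2: Improvement of the distance.}
We claim the following for any $\eta>0$: if $L$ is large and
$f\in\mathcal U(\eta_0,L/2)$ is close enough to $\M_\z$ in $H^1$, then $f$ is $\eta$-close
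to a sum with centers within $1$ of its own.

To see this, take $f_n\in\mathcal U(\eta_0,L_n/2)$ with $L_n\to\infty$, and
$\tilde Q_n\in\M_\z$ with $\|f_n-\tilde Q_n\|_{H^1}\to0$. Apply Proposition \ref{p:decomp}
to $\tilde Q_n$. The weak limit at the $k$-th center is $\eta_0$-close to the orbit of $Q_k$,
hence nonzero. So there are $N$ profiles, each a single wave with eigenvalue in $\z$. As
$\eta_0$ is small, the $k$-th is a rotation of a small translate of $Q_k$. The convergence
\eqref{decomp} holds in $H^1$ by interpolation, and the claim follows.

\step{Step 3: Continuity argument.}
By Proposition \ref{p:glue} and interpolation, $u_0$ is as close to $\M_\z$ in $H^1$ as we
wish if $\delta_0$ and $1/L_0$ are small. By Theorem \ref{thm:main}, so is $u(t)$ for all
$t$. Let $[0,T^*)$ be the maximal interval on which $u(t)\in\mathcal U(\eta_0,L/2)$. On it,
Step 2, \eqref{mod} and \eqref{speed} give \eqref{sumest} and $|\dot x_k-c_k|\le\epsilon$.
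We may assume $2\epsilon<\min_k(c_{k+1}-c_k)$ and $2\epsilon<\eta_0$. Then
$x_{k+1}(t)-x_k(t)\ge L-2$ and $u(t)\in\mathcal U(\eta_0/2,L-2)$. Hence $T^*=\infty$.

\step{Step 4: The bright case.}
Suppose that the $y_j$ in \eqref{Qy} are mutually $L/4$-separated. At points $x$ closest to
$y_k$, each $w_j$ with $j\ne k$ is within $Ce^{-\sigma|x-y_j|}$ of $0$ or $\infty$ in $\PP$.
Replace these $w_j$ by $0$ or $\infty$ and use \eqref{factor}. After interpolation we find
\begin{equation}\label{split}
\|Q_{\z,y,\gamma}-S(y+y',\gamma'-\gamma)\|_{H^1}\lesssim e^{-\sigma L},
\end{equation}
where $y',\gamma'$ depend only on $\z$ and the order of the $y_j$.

In particular $\dist_{H^1}(u_0,\M_\z)\lesssim\delta+e^{-\sigma L}$. By Theorem
\ref{thm:lip}, $u(t)$ is within $C(\delta+e^{-\sigma L})$ of some $Q_{\z,y,\gamma}$. By
\eqref{decay}, each $x_k(t)$ is within $O(1)$ of some $y_j$, so the $y_j$ are
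$L/4$-separated. Now \eqref{split} and \eqref{mod} complete the proof. \qed

\section{The optimal estimate for the algebraic traveling wave}\label{s:alg}

We prove Theorem \ref{thm:alg}. By scaling let $c=4$, so that the eigenvalue is $-1$ and
$\M$ is the orbit of
\[
Q=-4e^{2ix}\,\overline{D_0}/D_0^2,\qquad D_0=4x-i .
\]
Let $\tilde T=T(\tilde A,\tilde B)$ be its Darboux matrix; thus
$\det\tilde T=(1+\zeta)^2$. If $\psi_x=\LL_f\psi$ at $\zeta=\zeta_1\in\C_+$, then $D$ from
\eqref{explicit} satisfies
\begin{equation}\label{ReD}
\partial_x\Re D=2\big(|\psi_1|^2-\Re\zeta_1|\psi_2|^2\big)+2\Im(f\bar\psi_1\psi_2),
\qquad\Im D=-|\psi_2|^2 .
\end{equation}
For the upper bound we may assume $u_0\in\Sreg$ and $\|u_0-Q\|_{H^s}\le2\delta$. Put
$\eta=\delta^{1/2}$.

\step{Step 1: The eigenvalue moves by $O(\eta)$.}
By Lemma \ref{l:persist}, $a_{u_0}$ has a zero $\zeta_1=re^{i\theta}$ near $-1$. Let $\psi$
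be its exponentially decaying eigenfunction. Integrating \eqref{ReD} over $\R$ gives
$\|\psi\|^2\lesssim\int|u_0||\psi|^2$, so $\|\psi\|\lesssim\|\psi\|_{L^\infty}$.

The vector $\xi=\adj\tilde T(x,\zeta_1)\psi$ decays at both ends and solves
\[
\xi_x=\LL_0\xi+\adj\tilde T\,(\LL_{u_0}-\LL_Q)\psi .
\]
Integrating $\xi_1$ from $+\infty$ and $\xi_2$ from $-\infty$, we get
$\|\xi\|_{L^\infty}\lesssim\delta\|\psi\|$. Since $(1+\zeta_1)^2\psi=\tilde T\xi$, it follows
that $|1+\zeta_1|\lesssim\eta$. Removing $\zeta_1$, we obtain a solution $v$ with
$\|v\|^2=\|u_0\|^2-4\theta\lesssim\eta$.

\step{Step 2: The upper bound.}
Fix $t$, and now let $\psi$ be a solution of $\psi_x=\LL_v\psi$ spanning
$\ker T(x,\zeta_1)$. By \eqref{explicit}, $\beta=\theta+2\arg D$, and $\arg D$ runs from
$-\theta$ to $0$. So $\Re D$ vanishes somewhere. After a translation and a phase rotation we
may assume $\Re D(0)=0$ and $\psi(0)=(|\Re\zeta_1|^{1/2},1)$. Let
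\[
E(x)=\eta(1+|x|)+\Big|\int_0^x|v|\Big|,\qquad R=\sigma/\eta,
\]
with $\sigma$ so small that $E\ll1$ on $[-R,R]$. On this interval, Gronwall's inequality,
\eqref{ReD} and \eqref{explicit} give successively
\[
|\psi-(e^{ix},e^{-ix})|\lesssim E,\qquad|D-D_0|\lesssim(1+|x|)E,\qquad
|q-Q|\lesssim\frac E{1+|x|}.
\]
Since $|u-q|=|v|$, Hardy's inequality yields $\int_{-R}^R|u-Q|^2\lesssim\eta$. By
\eqref{beta},
\[
\int_{|x|>R}|u|^2\le\|v\|^2-4\arg D(R)+4\big(\theta+\arg D(-R)\big)
\lesssim\eta+R^{-1}\lesssim\eta .
\]
The same bound holds for $Q$. Hence $\dist_{L^2}(u(t),\M)\lesssim\delta^{1/4}$. Lemma
\ref{l:comp} at time $0$, \eqref{apriori}, and Lemma \ref{l:comp} at time $t$ give the same
bound in $H^s$.

\step{Step 3: Data with much radiation.}
Let $f\in C_c^\infty$. For the potential $Q+\tau f$, consider two solutions of \eqref{lax}:
the one equal to $e^{-i\zeta x}(\tilde A,\tilde B)$ to the left of the support of $f$, and
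the one equal to $e^{i\zeta x}(-\zeta\tilde B^*,\tilde A^*)$ to its right. Their Wronskian
$W(\zeta,\tau)$ is entire in $\zeta$ and smooth in $\tau\in\R$. It equals
$(1+\zeta)^2a_{Q+\tau f}(\zeta)$ on $\C_+$. Moreover
\[
W(\zeta,0)=(1+\zeta)^2,\qquad
h:=\partial_\tau W(-1,0)=2i\Im\int f\,\tilde B\,\overline{\tilde A(x,-1)}\,dx .
\]
Neither $\tilde B$ nor $\tilde A(x,-1)$ vanishes, so we can choose $f$ with $h\neq0$. By
Rouch\'e's theorem, $W(\cdot,\tau)$ has zeros $-1\pm\sqrt{-h\tau}+o(\sqrt\tau)$. As $h$ is
purely imaginary, one of them has imaginary part $\sim\sqrt\tau$.

Take $\tau$ to be a small multiple of $\delta$ and approximate $Q+\tau f$. We get
$u_0\in\Sreg$ with $\|u_0-Q\|_{H^{\max(s,1)}}\le\delta$ and a zero $\zeta_1$ of $a_{u_0}$
with $\pi-\arg\zeta_1\sim\eta$. After removing it,
\[
\|v\|^2=\|u_0\|^2-4\arg\zeta_1\sim\eta .
\]

\step{Step 4: The lower bound.}
We use the following case of the soliton resolution theorem of \cite{JLPS}: if
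$v(0)\in\Sreg$ and $a_v$ has no zero with $-4\Re\zeta\in[c_-,c_+]$, then
$v(t,x)=O(t^{-1/2})$ for $c_-t\le x\le c_+t$ as $t\to\infty$.

Here $v(0)\in\Sreg$ by \eqref{jost}. Since $\|v\|^2<2\pi$, Lemma \ref{l:remove} shows that
all zeros of $a_v$ have positive real part. So the theorem applies with $[c_-,c_+]=[2,6]$.

Let $e^{i\gamma}Q(\cdot-y(t))$ be an $L^2$-closest point of $\M$ to $u(t)$. By Theorem
\ref{thm:sum} with $N=1$, we have $|y(t)-4t|\le t+C$. For any fixed $R$, \eqref{beta}
therefore gives
\[
\int_{|x-y(t)|<R}|u|^2\le4\arg\zeta_1+o(1),\qquad\text{that is,}\qquad
\int_{|x-y(t)|>R}|u|^2\ge\|v\|^2-o(1).
\]
Letting $t\to\infty$ and then $R\to\infty$, we obtain
\[
\liminf_{t\to\infty}\dist_{L^2}(u(t),\M)\ge\|v\|\gtrsim\delta^{1/4}.
\]
This proves the theorem. \qed

\appendix
\section{The comparison in Sobolev spaces}\label{a:comp}

We prove Lemma \ref{l:comp}. For $\sigma\ge0$ let
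$Y^\sigma=\{f\in L^\infty:f_x\in H^\sigma\}$. This algebra acts by multiplication on
$H^{\sigma'}$ for $0\le\sigma'\le\sigma+1$, and composition with a smooth function is
Lipschitz on its bounded sets. Put $[p]_\sigma=\|p\|_{Y^\sigma}+\|B\|_{H^{\sigma+1}}$. The
system \eqref{D} has the form
\begin{equation}\label{form}
p_x=V(p)B+W(p)v,\qquad q(p)=V_1(p)B,
\end{equation}
where $V,W,V_1$ are real-linear maps depending smoothly on $p$, which stays in a compact
set. It has the same form with $u$ in place of $v$.

By \eqref{mass}, $u$ and $v$ are bounded in $L^2$. For $\zeta\in\C_+$,
\begin{equation}\label{Bint}
B(x,\zeta)=\int_{-\infty}^xe^{2i\zeta(x-y)}(\bar uA-\bar vA^*)\,dy .
\end{equation}
Using $N$ fixed values of $\zeta$, we get $\|B\|\lesssim1$, and then $[p]_0\lesssim1$. By
\eqref{form}, a bound on $[p]_\sigma$ implies one on $[p]_{\min(\sigma+1,s)}$. Thus
$[p]_s\lesssim1$. With $v=0$ this proves the first assertion. It also gives
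$\|g(p)v\|_{H^s}\sim\|v\|_{H^s}$.

Let $\tilde p$ be the free solution belonging to $Q$. By \eqref{jost}, for fixed
$\zeta\in\C_+$,
\[
A=P_{\z'}^*\mu_1^u+O(\|v\|),\qquad\tilde A=P_\z^*\mu_1^Q .
\]
So $\|A-\tilde A\|_{L^\infty}\lesssim d$, and \eqref{Bint} gives
$\|B-\tilde B\|_{L^2\cap L^\infty}\lesssim d$. Next,
\[
(p-\tilde p)_x=V(p)(B-\tilde B)+(V(p)-V(\tilde p))\tilde B+W(p)v .
\]
The same induction gives $[p-\tilde p]_\sigma\lesssim d+\|v\|_{H^\sigma}$ for
$0\le\sigma\le s$. Take $\sigma=\max(s-1,0)$ and interpolate. For every $\eta>0$,
\[
\|u-Q-g(p)v\|_{H^s}=\|q(p)-q(\tilde p)\|_{H^s}\le\eta\|v\|_{H^s}+C_\eta d .
\]
Both inequalities follow. \qed

\section{The gluing of the multi-solitons}\label{a:glue}

We prove Proposition \ref{p:glue}. Let $\z^k$ have size $N_k$, and let $p^k$ be the coprime
pair of $Q^k$ at $x=0$. Put
\[
G_k=\prod_{l<k}P_{\z^l}\prod_{l>k}P_{\z^l}^*,\qquad e_k=G_kp^k\in X_\z .
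\]
Let $U_k\subset\mathcal X_N$ be the open ball of radius $\rho$ about $e_k$, and let
$\Sigma_L\subset\R^m$ be as in Section \ref{s:sum}. We shall prove:
\begin{itemize}
\item[$(*)$] For each small $\rho$ there is $L$ such that, for every $\x\in\Sigma_L$, some
free solution in $X_\z$ satisfies $p(x_k)\in\overline{U_k}$ for all $k$.
\end{itemize}
This suffices. Indeed, as $\rho\to0$ and the separation tends to infinity,
$q(p)(\cdot+x_k)\to Q^k$ locally uniformly. By Lemma \ref{l:multi},
$\|q(p)\|^2\le4\Theta(\z)=\sum\|Q^k\|^2$. Hence $q(p)-\sum Q^k(\cdot-x_k)\to0$ in $L^2$. A
free solution which is not coprime has mass at most $4\Theta(\z)-4\min\arg\zeta_j$, so
eventually $q(p)\in\M_\z$.

\step{Step 1: Local coordinates.}
At $p^k=(A,B)$ we have $dF(\dot A,\dot B)=H+H^*$, with $H=\dot AA^*+\zeta\dot BB^*$. Since
$A^*$ and $B^*$ are coprime, $H$ can be any polynomial of degree at most $2N_k$ vanishing at
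$0$. So $dF$ has rank $2N_k$, while $\mathcal X_{N_k}$ has real dimension $4N_k$. Choose a
real-affine map $f_k:\mathcal X_N\to\R^{2N_k}$ with $f_k(e_k)=0$ such that
$p'\mapsto(F(p'),f_k(G_kp'))$ has invertible differential at $p^k$.

By the inverse function theorem, $p^k$ has a neighborhood $\mathcal N_k$, consisting of
coprime pairs, with the following property. For $G$ near $G_k$ and $\mathbf w$ near $\z^k$,
the map $p'\mapsto f_k(Gp')$ is injective on $\mathcal N_k\cap X_{\mathbf w}$. It has one
zero there, and this zero depends continuously on $(G,\mathbf w)$.

The greatest common divisor of the entries of $e_k$ is $G_k$. By compactness, if $\rho$ is
small, every factorization $Gp'\in\overline{U_k}$ with $G(0)=1$ satisfies:
\begin{itemize}
\item[(i)] $\deg G\le N-N_k$, and in case of equality $G$ is near $G_k$ and
$p'\in\mathcal N_k$;
\item[(ii)] if all zeros of $G$ lie in $\z\cup\bar\z$, then $G$ divides $G_k$.
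\end{itemize}

\step{Step 2: An a priori bound.}
We claim that there are $L$ and a neighborhood $\mathcal O$ of $\z$ with the following
property. Let $\z'\in\mathcal O$ and $\x\in\Sigma_L$, and let $p$ be a free solution in
$X_{\z'}$ with
\begin{equation}\label{bvp}
p(x_k)\in\overline{U_k},\qquad f_k(p(x_k))=0\qquad(1\le k\le m).
\end{equation}
Then $p$ is coprime and $p(x_k)\in U_k$.

Consider solutions $p_n$ of \eqref{bvp} with $\z'_n\to\z$ and separation tending to infinity.
Along a subsequence $p_n(x_k^n)\to\hat G_k\hat p^k$, with $\hat p^k$ coprime of spectrum
$\hat\z^k$. By (ii), $\hat G_k$ divides $G_k$, so $\hat\z^k\supset\z^k$. On the other hand,
by Fatou's lemma,
\[
4\sum_k\Theta(\hat\z^k)\le\liminf\|q(p_n)\|^2\le4\Theta(\z).
\]
Thus $\hat\z^k=\z^k$ and $\hat G_k=G_k$, and $p_n$ is coprime for large $n$. By (i) and Step
1, $\hat p^k=p^k$. So $p_n(x_k^n)\to e_k$, which proves the claim.

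\step{Step 3: The degree.}
Fix a simple bright $\z'\in\mathcal O$, very close to $\z$ and labeled so that $\zeta_j'$ is
near $\zeta_j$. Put $p_b(x)=\TT_{\z'}((b_je^{2i\zeta_j'x})_j)$ and
\[
\Omega_\x=\{b\in(\C^*)^N:p_b(x_k)\in U_k\text{ for all }k\},\qquad
\Phi_\x(b)=\big(f_k(p_b(x_k))\big)_k\in\R^{2N}.
\]
The conditions \eqref{bvp} are closed in $b\in(\PP)^N$. By Step 2, the zeros of $\Phi_\x$ in
$\Omega_\x$ therefore form a compact set, locally uniformly in $\x\in\Sigma_L$. So the Brouwer
degree $\deg(\Phi_\x,\Omega_\x,0)$ is defined and is constant on the convex set $\Sigma_L$. We
compute it by sending the separation to infinity with $\z'$ fixed.

Take a sequence of zeros and pass to limits $w_j^k=\lim b_je^{2i\zeta_j'x_k}\in\PP$. The sets
$I_k=\{j:w_j^k\in\C^*\}$ are disjoint. Since $\TT_{\z'}(w^k)\in\overline{U_k}$, (i) gives
$|I_k|\ge N_k$. So $I=(I_k)$ is a partition with $|I_k|=N_k$, and
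\[
\TT_{\z'}(w^k)=G_k^Ip'_k,\qquad
G_k^I=\prod_{l<k}P_{\z'_{I_l}}\prod_{l>k}P^*_{\z'_{I_l}},\qquad
p_k'\in\mathcal N_k\cap X_{\z'_{I_k}} .
\]
Call $I$ admissible if $(\zeta_j)_{j\in I_k}$ is $\z^k$ for every $k$. If $\z'$ is close enough
to $\z$, only admissible partitions occur. Indeed, if a fixed $I$ occurs along a sequence
$\z'\to\z$, then $G_k^I\to G_k$ by (ii), and this forces admissibility.

Fix an admissible $I$, and use the variables $\tilde b_j=b_je^{2i\zeta_j'x_k}$ for $j\in I_k$.
By \eqref{factor}, $\Phi_\x$ converges locally uniformly to the product of the maps
\begin{equation}\label{limitmap}
w\longmapsto f_k\big(G\,\TT_{\mathbf w}(w)\big),\qquad w\in(\C^*)^{N_k},\quad
G=G_k^I,\quad\mathbf w=\z'_{I_k}.
\end{equation}
Here $w$ is obtained from $\tilde b$ by permuting the coordinates and multiplying them by
nonzero complex constants, which preserves orientation.

By Step 1, \eqref{limitmap} is injective on $\TT_{\mathbf w}^{-1}(\mathcal N_k)$ and has one
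zero there. At this zero $G\TT_{\mathbf w}(w)\in U_k$, because $\z'$ is close to $\z$. The
local degree is $\pm1$ and is locally constant in $(G,\mathbf w)$. Now $G$ ranges over a ball
about $G_k$, and $\mathbf w$ over the tuples of distinct points of $\C_+$ near a fixed ordering
of $\z^k$. The latter form a convex open set minus finitely many complex hyperplanes, hence a
connected set. So the sign does not depend on $I$.

For large separation, small neighborhoods of these limiting zeros, one for each admissible $I$,
correspond to disjoint subsets of $\Omega_\x$. By the preceding compactness argument they contain
all zeros of $\Phi_\x$. Therefore
\[
\deg(\Phi_\x,\Omega_\x,0)=\pm\#\{\text{admissible partitions}\}\ne0 .
\]

\step{Step 4: Conclusion.}
Thus \eqref{bvp} has a solution for every $\x\in\Sigma_L$ and every simple bright $\z'$ close to
$\z$. Fix $\x$ and let $\z'\to\z$. A subsequence of these free solutions converges to a free
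solution in $X_\z$, which proves $(*)$. \qed

\end{document}
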